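\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\dfn}{\stackrel{\triangle}{=}}
\newcommand{\exe}{\stackrel{\cdot}{=}}
\newcommand{\lea}{\stackrel{\mbox{\tiny (a)}}{\le}}
\newcommand{\leb}{\stackrel{\mbox{\tiny (b)}}{\le}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\bE}{\boldsymbol{E}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\bN}{\boldsymbol{N}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bV}{\boldsymbol{V}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bY}{\boldsymbol{Y}}
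\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Pc}{P_{\mathrm{c}}}
\newcommand{\Pe}{P_{\mathrm{e}}}
\allowdisplaybreaks

\begin{document}

\title{Codebook Mismatch Cannot Be Compensated by the Code:\\
The Capacity of Lattice Decoding on Every Gaussian Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Gaussian channels with codes that are arbitrary subsets of a shifted lattice. The encoder uses only the subset, which meets the power constraint, whereas the decoder searches the entire lattice with the maximum likelihood metric. This codebook mismatch is known to be harmless if the metric is suitably modified. We determine its exact cost when the metric is kept and the lattice and the subset are optimized instead. For white noise and signal-to-noise ratio $S$, the capacity is $S/(2e)$ nats for $S\le e$ and $\frac12\log S$ for $S\ge e$. Thus, the minimum energy per bit is $e$ times Shannon's, and Loeliger's conjecture holds exactly when $S\ge e$. For colored noise, an on--off rule replaces water-filling. The same formula governs zero-forcing lattice precoding. For white noise, we also find the exact correct-decoding exponent at all rates above capacity. The converses rest on a sharp monotonicity property of the R\'enyi entropies of Gaussian noise reduced modulo a lattice. This property also shows that all lattices that achieve the Poltyrev limit have the same theta series on the exponential scale, and that their duals have asymptotically optimal smoothing parameters.
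\end{abstract}

\section{Introduction}

Linear codes and lattices are attractive because their decoders can exploit the group structure. A good channel input, on the other hand, usually has a non-uniform distribution, which a group does not provide. A common solution, used for example in probabilistic amplitude shaping \cite{BSS15}, is to transmit only a shaped subset of a linear code and to let the decoder search the whole code. Merhav and B\"ocherer \cite{MB22} analyzed this {\em codebook mismatch} for random linear codes on discrete memoryless channels (see also \cite{AR13}). They showed that a properly chosen additive metric attains the random coding exponent of constant composition codes, and that near the mutual information this metric becomes the maximum a posteriori (MAP) metric. The maximum likelihood (ML) metric does considerably worse. Since these are statements about an ensemble, they do not tell whether the metric has to be changed. A cleverly chosen linear code might work well with the ML metric.

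For the Gaussian channel, this question has a long history. There, the linear code is a lattice, the shaped subset consists of lattice points of small energy, and ML decoding on the full lattice is called {\em lattice decoding}. De Buda \cite{deBuda75}, Poltyrev \cite{Poltyrev94} and Loeliger \cite{Loeliger97} showed that lattice decoding achieves the rate $\frac12\log S$, where $S$ is the signal-to-noise ratio (SNR). Loeliger conjectured that no higher rate is possible (see also the accounts in \cite{EZ04,DZB18}). Later works reached the Shannon capacity, $\frac12\log(1+S)$, by changing the decoder. Urbanke and Rimoldi \cite{UR98} restricted the search to the shaped subset. Erez and Zamir \cite{EZ04} kept the full lattice, but scaled the channel output by the minimum mean square error (MMSE) coefficient. This scaling amounts to using the MAP metric \cite{LB14,CDL19}, so it is the Gaussian counterpart of the compensation in \cite{MB22}. These results bypass the conjecture. We are not aware of a published converse for lattice decoding that is below the Shannon capacity.

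The difficulty is the following. Reliable decoding forces the lattice to have a large determinant. If the number of lattice points in a ball were always close to the volume of the ball divided by the determinant, then the conjecture would follow. But this estimate is only an average over the center of the ball, and a particular ball can contain exponentially more points. What is needed is an upper bound on the number of points that is exact on the exponential scale. The reverse Minkowski theorem \cite{DR16,RS24} bounds this number through the determinants of sublattices, but not with such accuracy. Chung, Dadush, Liu and Peikert \cite{CDLP13} bounded the theta series by the reciprocal of the probability of correct decoding, which leads only to the rate $S/2$ at low SNR. The closest result of the required accuracy concerns binary codes. It is Samorodnitsky's inequality \cite{Samorodnitsky20}, in the sharp form used in \cite{HSS21}, which bounds the weight enumerator of a linear code by its equivocation on an erasure channel. Its proof works one coordinate at a time, and does not seem to extend to lattices.

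In this work, we address the following questions:
\begin{enumerate}
\item For a given Gaussian channel, what is the highest rate achievable by lattice decoding, when the lattice, its shift and the shaped subset are all arbitrary?
\item How do the probabilities of error and of correct decoding behave on the two sides of this rate?
\end{enumerate}
We answer the first question completely. For every dimension, noise covariance and energy, we determine the logarithm of the largest code size up to a term of the order of its square root. The answer is that nothing beats a random lattice placed in a suitable subspace. In particular, no choice of the lattice can replace the modification of the metric. The same formula applies to zero-forcing lattice precoding. As for the second question, in the case of white noise we find the correct-decoding exponent at all rates and all SNRs. For $S>e$, we also find the dispersion and the reliability function near capacity.

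The direct parts are standard. The new contribution is the converse, which follows from one inequality. Reduce Gaussian noise modulo a lattice, and let the order of its R\'enyi entropy and its variance increase together, in the way that would keep the entropy constant without the reduction. We prove that for orders up to two, the entropy never decreases. Low orders are related to decoding, and order two is related to the theta series.

The paper is organized as follows. Section \ref{notation} fixes the notation, and Section \ref{ps} defines the two coding schemes. Section \ref{main} states and discusses the results. Section \ref{proofs} contains the proofs, with two known lemmas deferred to the appendices.

\section{Notation}
\label{notation}

Random vectors are denoted by bold capital letters and their realizations by bold lower case letters. Expectation is denoted by $\bE\{\cdot\}$ and the Euclidean norm by $\|\cdot\|$. Logarithms are natural, and $\log^+a=\max\{0,\log a\}$. We write $a_n\exe b_n$ if $\frac1n\log(a_n/b_n)\to0$. The letter $\bG$ stands for a standard Gaussian vector, $Q(\cdot)$ is the standard Gaussian tail function, and
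\begin{equation}
g_t(\bx)=(2\pi t)^{-n/2}\exp\{-\|\bx\|^2/(2t)\},\qquad \bx\in\reals^n.
\end{equation}

Lattices have full rank. The determinant of a lattice $\Lambda\subset\reals^n$ is denoted by $\det\Lambda$, its dual by $\Lambda^*$, and its Euclidean Voronoi cell by $\calV$ or $\calV(\Lambda)$. We define
\begin{equation}
p_t(\bx)=\sum_{\bv\in\Lambda}g_t(\bx-\bv),\qquad
\Theta_\Lambda(t)=\sum_{\bv\in\Lambda}e^{-\|\bv\|^2/(2t)},\qquad
\Pc(\Lambda,t)=\int_{\calV}g_t(\bx)\,\mathrm{d}\bx .
\end{equation}
Thus, $p_t$ is the density of $\sqrt t\,\bG$ reduced modulo $\Lambda$. It is even, $\Lambda$-periodic, smooth and positive, and it satisfies $\partial_tp_t=\frac12\Delta p_t$. Its R\'enyi entropy of order $\alpha$ is
\begin{equation}
H_\alpha(t)=\frac{1}{1-\alpha}\log\int_{\calV}[p_t(\bx)]^\alpha\,\mathrm{d}\bx ,
\end{equation}
where $H_1$ is the Shannon entropy and $H_\infty(t)=-\log\max_{\bx}p_t(\bx)$. More generally, $h(\bZ\bmod\Lambda)$ is the differential entropy of a random vector reduced modulo $\Lambda$.

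Since $p_t(\by)=\int_{\calV}p_{t/2}(\bx)p_{t/2}(\by-\bx)\,\mathrm{d}\bx$, the Cauchy--Schwarz inequality shows that $p_t$ is maximized at the origin. It follows that
\begin{equation}
\label{minentropy}
H_\infty(t)=H_2(t/2)=\frac n2\log(2\pi t)-\log\Theta_\Lambda(t).
\end{equation}

\section{Problem Setting}
\label{ps}

The channel is $\bY=\bx+\bZ$, where $\bx\in\reals^n$ and $\bZ$ is a zero-mean Gaussian vector whose covariance matrix $\Sigma$ has the eigenvalues $0<\sigma_1^2\le\cdots\le\sigma_n^2$. This model includes channels with an invertible gain matrix, after inversion of that matrix at the receiver. The {\em white} case is $\Sigma=\sigma^2I$ with available energy $\calE=nP$, and then $S=P/\sigma^2$.

A {\em lattice code} consists of a lattice $\Lambda$, a shift $\bu\in\reals^n$, and a set $\calC\subset\Lambda+\bu$ of $M$ points that satisfies
\begin{equation}
\frac1M\sum_{\bx\in\calC}\|\bx\|^2\le\calE.
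\end{equation}
No other structure is imposed on $\calC$. The {\em lattice decoder} outputs
\begin{equation}
\label{decoder}
\hat{\bx}(\by)=\mathop{\mathrm{arg\,min}}_{\bx\in\Lambda+\bu}\,(\by-\bx)^{\mathsf T}\Sigma^{-1}(\by-\bx),
\end{equation}
and an error occurs if this is not the transmitted point. The codebook mismatch lies in the fact that the minimum is over $\Lambda+\bu$ rather than $\calC$. For every codeword, the probability of correct decoding is $\Pc=\Pc(\Sigma^{-1/2}\Lambda,1)$, and we put $\Pe=1-\Pc$. Let $M^*(\calE,\epsilon)$ be the supremum of $M$ over all lattice codes with $\Pe\le\epsilon$.

\begin{remark}
A decoder that commutes with translations by $\Lambda$ has a fundamental domain as its decision region, so it cannot do better than (\ref{decoder}). Our converse therefore applies to all such decoders. It also applies to probabilistic shaping, with the input entropy in place of $\log M$.
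\end{remark}

The second scheme is zero-forcing lattice precoding, that is, the modulo-lattice transformation of \cite{EZ04,ESZ05} without MMSE scaling. The two terminals share a dither $\bU$, uniform over $\calV(\Lambda)$. To convey a point $\bc$, the transmitter sends the representative of $\bc+\bU$ in $\calV(\Lambda)$. The receiver forms $(\bY-\bU)\bmod\Lambda=(\bc+\bZ)\bmod\Lambda$. The average energy of this scheme, and the capacity per block of the resulting channel, are
\begin{equation}
\calE(\Lambda)=\frac{1}{\det\Lambda}\int_{\calV}\|\bx\|^2\,\mathrm{d}\bx,\qquad
I(\Lambda)=\log\det\Lambda-h(\bZ\bmod\Lambda).
\end{equation}
Here, the code from which $\bc$ is taken need not be linear. Let $I^*(\calE)$ be the supremum of $I(\Lambda)$ subject to $\calE(\Lambda)\le\calE$.

We will show that both $\log M^*$ and $I^*$ are determined by
\begin{equation}
\label{Ldef}
L(\calE)\dfn\min_{s>0}\left\{\frac{\calE}{2s}+\frac12\sum_{j=1}^n\log^+\frac{s}{e\sigma_j^2}\right\}.
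\end{equation}
In the white case, the minimum is attained at $s=\max\{P,e\sigma^2\}$, and $L(nP)=nC(S)$, where
\begin{equation}
\label{Cdef}
C(S)\dfn\begin{cases}S/(2e),& S\le e,\\[2pt] \frac12\log S,& S\ge e.\end{cases}
\end{equation}

\section{Main Results}
\label{main}

The first theorem determines the capacities of both schemes.

\begin{theorem}
\label{thm:capacity}
Let $n$, $\Sigma$ and $\calE>0$ be arbitrary, and write $L=L(\calE)$.
\begin{enumerate}
\item For every $\epsilon\in(0,1)$, with $\delta=\log\frac{1}{1-\epsilon}$,
\begin{equation}
\label{mainbounds}
L-\sqrt{2L/\epsilon}-\log\frac5\epsilon\;\le\;\log M^*(\calE,\epsilon)\;\le\;L+\sqrt{2L\delta}+\delta .
\end{equation}
\item $L-o(L)\le I^*(\calE)\le L$, where $o(L)/L\to0$ as $L\to\infty$, uniformly in $n$ and $\Sigma$.
\end{enumerate}
In particular, for white noise, the capacity of lattice decoding is $C(S)$ at every SNR, and the strong converse holds.
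\end{theorem}

\begin{remark}
The function $C(S)$ is the concave envelope of $\frac12\log^+S$. For $S<e$, it is achieved by using only a fraction $S/e$ of the coordinates, each at SNR $e$. So Loeliger's formula fails below $e$ for an elementary reason. The theorem says that this is the only way in which it fails.
\end{remark}

The second theorem refines the white case. Let $\Pc^*(n,R)$ be the supremum of $\Pc$ over all lattice codes with $M\ge e^{nR}$, and let $\Pe^*(n,R)=1-\Pc^*(n,R)$. For $\lambda>0$, define
\begin{equation}
T_\lambda\dfn(1+1/\lambda)^\lambda,
\end{equation}
which increases from $1$ to $e$.

\begin{theorem}
\label{thm:exponents}
Let the noise be white.
\begin{enumerate}
\item For every $S>0$ and every $R>C(S)$,
\begin{equation}
\label{correctexp}
\lim_{n\to\infty}-\frac1n\log\Pc^*(n,R)=\max_{\lambda>0}\frac{R-C(eS/T_\lambda)}{1+\lambda}.
\end{equation}
\item For $S>e$ and $\max\{\frac12,\frac12\log\frac S2\}\le R<C(S)$, with $\mu=Se^{-2R}$,
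\begin{equation}
\lim_{n\to\infty}-\frac1n\log\Pe^*(n,R)=\frac12(\mu-1-\log\mu).
\end{equation}
\item For $S>e$ and every $\epsilon\in(0,1)$,
\begin{equation}
\log M^*(nP,\epsilon)=\frac n2\log S-\sqrt{\frac n2}\,Q^{-1}(\epsilon)+O(\log n).
\end{equation}
\end{enumerate}
\end{theorem}

The exponent in part 2 and the dispersion in part 3 are those found in \cite{Poltyrev94} and \cite{IZF13} for infinite constellations of a given density. The new assertion is that no choice of a finite subset improves on them.

All the converse bounds come from the next theorem. Let $\tau(\alpha)\dfn\alpha^{1/(1-\alpha)}$, with $\tau(1)=1/e$.

\begin{theorem}
\label{thm:entropy}
Let $\Lambda\subset\reals^n$ be any lattice and let $T>0$.
\begin{enumerate}
\item The function $\alpha\mapsto H_\alpha(\tau(\alpha)T)$ is non-decreasing on $(0,2]$, and its value at $\alpha=2$ is $H_\infty(T)$.
\item We have
\begin{equation}
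\label{sandwich}
\log\int_{\calV}e^{-\|\bx\|^2/(2T)}\,\mathrm{d}\bx\;\le\;H_1(T/e)\;\le\;H_\infty(T).
\end{equation}
\item For all $\lambda>0$ and $t>0$,
\begin{equation}
\label{thetabound}
\Theta_\Lambda(T_\lambda t)\cdot[\Pc(\Lambda,t)]^{1+\lambda}\le1 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The inequality between the two outer members of (\ref{sandwich}), which is also the limit $\lambda\to0$ of (\ref{thetabound}), is the bound of \cite{CDLP13}. As $T\to0$, both outer members equal $\frac n2\log(2\pi T)+o(1)$. Hence, for any fixed lattice, $e$ is the only constant for which (\ref{sandwich}) can hold for all $T$.
\end{remark}

The rest of this section discusses these results.

\subsection{Numerical Example and Colored Noise}

Table \ref{table1} compares $C(S)$ with the Shannon capacity, which is attained on the full lattice with the MAP metric \cite{EZ04,CDL19}. The loss of the ML metric is largest at $S=e-1$, where it equals $1/(2e)$ nats, or about $0.265$ bits. At low SNR, the ML metric retains a fraction $1/e$ of the capacity. The minimum $E_b/N_0$ of lattice decoding is therefore $e\log2$, or $2.75$ dB, which is $4.34$ dB above the Shannon limit.

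\begin{table}[h]
\centering
\begin{tabular}{l|cccccc}
$S$ & $1/4$ & $1$ & $e-1$ & $2$ & $e$ & $10$\\ \hline
MAP metric, $\frac12\log(1+S)$ & 0.161 & 0.500 & 0.721 & 0.792 & 0.947 & 1.730\\
ML metric, best lattice, $C(S)$ & 0.066 & 0.265 & 0.456 & 0.531 & 0.721 & 1.661\\
Loeliger's formula, $\frac12\log^+S$ & 0 & 0 & 0.390 & 0.500 & 0.721 & 1.661
\end{tabular}
\caption{Rates in bits per channel use when the decoder searches the full lattice.}
\label{table1}
\end{table}

Next, let the noise be stationary, with a continuous positive spectral density $N(\omega)$. By Szeg\H{o}'s theorem, and since the objective in (\ref{Ldef}) is convex in $\log s$, the capacity of both schemes is
\begin{equation}
\lim_{n\to\infty}\frac{L(nP)}{n}=\min_{s>0}\left\{\frac{P}{2s}+\frac{1}{4\pi}\int_{-\pi}^{\pi}\log^+\frac{s}{eN(\omega)}\,\mathrm{d}\omega\right\}.
\end{equation}
The optimal input has the same spectral density $s$ at all active frequencies. Frequencies with $s/N(\omega)>e$ are active, and those with $s/N(\omega)<e$ are not. Thus, the threshold $e$ matters whenever part of the band is too noisy to be used, even if the average SNR is high.

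\subsection{Lattices That Achieve the Poltyrev Limit}

A sequence of lattices $\Lambda_n\subset\reals^n$ {\em achieves the Poltyrev limit} at $\sigma^2$ if $(\det\Lambda_n)^{2/n}\to2\pi e\sigma^2$ and $\Pc(\Lambda_n,t)\to1$ for every $t<\sigma^2$. The {\em flatness factor} \cite{LLBS14} of a lattice $\Lambda$ at variance $t$ is $\max_{\bx}|p_t(\bx)\det\Lambda-1|$. Since $p_t(\boldsymbol 0)\ge(2\pi t)^{-n/2}$, it cannot tend to zero if $2\pi t$ is below the limit of $(\det\Lambda)^{2/n}$.

\begin{corollary}
\label{cor}
Let $\{\Lambda_n\}$ be any sequence that achieves the Poltyrev limit at $\sigma^2$.
\begin{enumerate}
\item For every $t>0$, we have $\Theta_{\Lambda_n}(t)\exe1+(2\pi t)^{n/2}/\det\Lambda_n$, which is the mean theta series of a random lattice of the same determinant.
\item The flatness factor of $\Lambda_n^*$ tends to zero at every variance $t$ with $2\pi t>\lim_n(\det\Lambda_n^*)^{2/n}$.
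\end{enumerate}
\end{corollary}

To see this, let $T<e\sigma^2$, and choose $\lambda$ with $T/T_\lambda<\sigma^2$. Then (\ref{thetabound}) gives $\Theta_{\Lambda_n}(T)\to1$. The function $\Theta_\Lambda(t)$ increases with $t$, while $p_t(\boldsymbol 0)=\max_{\bx}p_t(\bx)$ does not. Therefore,
\begin{equation}
\max\left\{1,\frac{(2\pi t)^{n/2}}{\det\Lambda_n}\right\}\le\Theta_{\Lambda_n}(t)\le\max\left\{1,(t/T)^{n/2}\right\}\Theta_{\Lambda_n}(T),
\end{equation}
where the left inequality uses $p_t(\boldsymbol 0)\ge1/\det\Lambda_n$. Letting $T\uparrow e\sigma^2$ proves part 1. By Poisson summation, the flatness factor of $\Lambda_n^*$ at variance $t$ equals $\Theta_{\Lambda_n}(1/(4\pi^2t))-1$. The condition in part 2 says exactly that $1/(4\pi^2t)<e\sigma^2$, and so part 2 follows.

Theorem \ref{thm:entropy} can also be read in terms of $D_\alpha(t)=\log\det\Lambda-H_\alpha(t)$, the R\'enyi divergence of the reduced noise from the uniform distribution. It gives $D_\infty(T)\le D_\alpha(\tau(\alpha)T)$ for $\alpha\le2$, and in particular $D_\infty(et)\le D_1(t)$. For random lattices, the variances needed for smoothing in these two senses are known to differ by a factor of $e$ \cite{LLBS14,LLB23}. We see that no lattice has a larger gap. Comparisons between weak and strong smoothing were asked for by Saloff-Coste (see \cite{DR16}), and were obtained up to polylogarithmic factors in \cite{DR16,RS24}. The coding theorems above require the exact constants.

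\section{Proofs of the Theorems}
\label{proofs}

We prove Theorem \ref{thm:entropy} first, since the other two theorems depend on it.

\subsection{Proof of Theorem \ref{thm:entropy}}

As in Gross's proof of hypercontractivity \cite{Gross75}, we differentiate along a path on which the order and the variance both change. For given $\alpha$ and $t$, define the tilted density $q=p_t^\alpha/\int_{\calV}p_t^\alpha$ on $\calV$, and let
\begin{equation}
D=\int_{\calV}q\log\frac{q}{p_t},\qquad J=\int_{\calV}q\,\|\nabla\log p_t\|^2 .
\end{equation}
The function $p_t$ is smooth and positive on the compact torus $\reals^n/\Lambda$. We may therefore differentiate under the integral sign and integrate by parts without boundary terms. For $\alpha\ne1$,
\begin{align}
\frac{\partial H_\alpha(t)}{\partial\alpha}
&=\frac{(1-\alpha)\int_{\calV}q\log p_t+\log\int_{\calV}p_t^\alpha}{(1-\alpha)^2}=-\frac{D}{(1-\alpha)^2},\\
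\frac{\partial H_\alpha(t)}{\partial t}
&=\frac{\alpha}{2(1-\alpha)}\cdot\frac{\int_{\calV}p_t^{\alpha-1}\Delta p_t}{\int_{\calV}p_t^\alpha}=\frac{\alpha J}{2}.
\end{align}
Also,
\begin{equation}
\frac{\tau'(\alpha)}{\tau(\alpha)}=\frac{1-\alpha+\alpha\log\alpha}{\alpha(1-\alpha)^2}.
\end{equation}
Hence, with $t=\tau(\alpha)T$,
\begin{equation}
\label{derivative}
\frac{\mathrm{d}}{\mathrm{d}\alpha}H_\alpha(\tau(\alpha)T)=\frac{1}{(1-\alpha)^2}\left[\frac t2(1-\alpha+\alpha\log\alpha)J-D\right].
\end{equation}
Since $H_\alpha(t)$ is jointly continuous, also at $\alpha=1$, and $\tau(2)=\frac12$, part 1 follows from (\ref{minentropy}) and the next lemma.

\begin{lemma}
\label{lem:key}
For every lattice, every $t>0$, and every $\alpha\in(0,2]$ with $\alpha\ne1$,
\begin{equation}
\label{key}
D\le\frac t2(1-\alpha+\alpha\log\alpha)J .
\end{equation}
\end{lemma}

The Gaussian logarithmic Sobolev inequality gives (\ref{key}) only with the larger factor $(1-\alpha)^2$. The factor we need appears in an inequality of Fathi, Indrei and Ledoux \cite{FIL16} for centered measures with spectral gap $\alpha$. The measure that arises here need not have such a gap. Our main observation is that it splits into components that do, and that $\nabla\log p_t$ has zero mean on each component.

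We use the following known bound on maximal correlation \cite[Theorem~1.1]{KO25}. A proof is included in Appendix A.

\begin{lemma}
\label{lem:corr}
Let $\bX$ have a density $e^{-W}$ on $\reals^n$, where $W$ is smooth and $\nabla^2W\succeq\alpha I$ with $\alpha>0$. Let $\bY=\sqrt\gamma\,\bX+\bG$, with $\gamma>0$ and $\bG$ independent of $\bX$. Then, for every bounded measurable $\phi$ with $\bE\{\phi(\bX)\}=0$,
\begin{equation}
\bE\left\{\big(\bE\{\phi(\bX)|\bY\}\big)^2\right\}\le\frac{\gamma}{\alpha+\gamma}\,\bE\{\phi^2(\bX)\}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Replacing $\Lambda$ by $\Lambda/\sqrt t$ and $t$ by $1$ changes neither $D$ nor $tJ$, so we assume $t=1$. Write
\begin{equation}
p=p_1,\qquad \ell=\log p,\qquad f=\frac{p^{\alpha-1}}{\int_{\calV}p^\alpha}.
\end{equation}
Since $f$ is periodic, $g_1f$ is a probability density on $\reals^n$, and its reduction modulo $\Lambda$ is $pf=q$. Let $\bX$ have the density $g_1f$. Then
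\begin{equation}
D=\bE\{\log f(\bX)\},\qquad J=\bE\{\|\nabla\ell(\bX)\|^2\}.
\end{equation}

{\em Step 1: An integral formula for $D$.} This is the standard heat-flow representation of relative entropy (see, e.g., \cite{Lehec13}). For $0\le r<1$, let $f_r=g_{1-r}*f$, and let $f_1=f$. These functions are periodic and smooth, they are uniformly bounded away from zero, and $\partial_rf_r=-\frac12\Delta f_r$. Put $F(r)=\int_{\reals^n}g_rf_r\log f_r$. Then $F(1)=D$. Also, $F(r)\to0$ as $r\to0$, because $f_0(\boldsymbol 0)=\int g_1f=1$. Integration by parts gives
\begin{equation}
F'(r)=\int_{\reals^n}g_r\left(\tfrac12\Delta+\partial_r\right)(f_r\log f_r)=\frac12\int_{\reals^n}g_rf_r\,\|\nabla\log f_r\|^2 .
\end{equation}
For $0<r<1$, let $\bY_r=r\bX+\sqrt{r(1-r)}\,\bG$, with $\bG$ independent of $\bX$. The joint density of $(\bX,\bY_r)$ is
\begin{equation}
f(\bx)g_1(\bx)g_{r(1-r)}(\by-r\bx)=f(\bx)g_{1-r}(\bx-\by)g_r(\by).
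\end{equation}
Thus, $\bY_r$ has the density $g_rf_r$, and
\begin{equation}
\bE\{\nabla\log f(\bX)|\bY_r=\by\}=\frac{(g_{1-r}*\nabla f)(\by)}{f_r(\by)}=\nabla\log f_r(\by).
\end{equation}
As $\nabla\log f=(\alpha-1)\nabla\ell$, we obtain
\begin{equation}
\label{representation}
D=\frac{(1-\alpha)^2}{2}\int_0^1\bE\left\{\big\|\bE\{\nabla\ell(\bX)|\bY_r\}\big\|^2\right\}\mathrm{d}r .
\end{equation}

{\em Step 2: Conditioning on a lattice point.} Given $\bX=\bx$, draw $\bV\in\Lambda$, independently of $\bG$, according to
\begin{equation}
\Pr\{\bV=\bv|\bX=\bx\}=\frac{g_1(\bx-\bv)}{p(\bx)}.
\end{equation}
In other words, $\bX-\bV$ is a second Gaussian sample from the coset of $\bX$. (Passing from two samples to their sum and difference is also the idea behind the inequality of \cite{RS17}.) Given $\bV=\bv$, the density of $\bX$ is proportional to $g_1(\bx)g_1(\bx-\bv)[p(\bx)]^{\alpha-2}$, and hence to $e^{-W_{\bv}(\bx)}$, where
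\begin{equation}
W_{\bv}(\bx)=\|\bx-\bv/2\|^2+(2-\alpha)\ell(\bx).
\end{equation}
This density has two properties.

First, up to an additive constant,
\begin{equation}
\ell(\bx)+\frac{\|\bx\|^2}{2}=\log\sum_{\bw\in\Lambda}\exp\left\{\langle\bx,\bw\rangle-\frac{\|\bw\|^2}{2}\right\},
\end{equation}
which is convex. So $\nabla^2\ell\succeq-I$, and since $\alpha\le2$,
\begin{equation}
\label{convexity}
\nabla^2W_{\bv}\succeq2I-(2-\alpha)I=\alpha I.
\end{equation}

Second, $\ell$ is even and $\Lambda$-periodic, so that $\ell(\bv-\bx)=\ell(\bx)$. The reflection $\bx\mapsto\bv-\bx$ therefore preserves $W_{\bv}$ and changes the sign of $\nabla\ell$. As $\nabla\ell$ is bounded, this implies
\begin{equation}
\label{centering}
\bE\{\nabla\ell(\bX)|\bV=\bv\}=\boldsymbol 0\qquad\mbox{for every }\bv\in\Lambda.
\end{equation}

{\em Step 3: Contraction.} The vector $\bY_r$ is a positive multiple of $\sqrt\gamma\,\bX+\bG$, with $\gamma=r/(1-r)$. Hence,
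\begin{align}
\bE\left\{\big\|\bE\{\nabla\ell(\bX)|\bY_r\}\big\|^2\right\}
&\lea\bE\left\{\big\|\bE\{\nabla\ell(\bX)|\bY_r,\bV\}\big\|^2\right\}\nonumber\\
&\leb\frac{\gamma}{\alpha+\gamma}\,\bE\{\|\nabla\ell(\bX)\|^2\}\nonumber\\
&=\frac{r}{\alpha+(1-\alpha)r}\,J,
\end{align}
where (a) is Jensen's inequality. In (b), we have applied Lemma \ref{lem:corr} to each component of $\nabla\ell$, conditionally on $\bV=\bv$, and averaged over $\bv$. The assumptions of that lemma hold by (\ref{convexity}) and (\ref{centering}). Finally,
\begin{equation}
\int_0^1\frac{r\,\mathrm{d}r}{\alpha+(1-\alpha)r}=\frac{1-\alpha+\alpha\log\alpha}{(1-\alpha)^2},
\end{equation}
and substitution in (\ref{representation}) yields (\ref{key}).
\end{proof}

This proves part 1 of the theorem. For parts 2 and 3, let $0<\alpha<1$, $\lambda=\alpha/(1-\alpha)$ and $t'=\tau(\alpha)T$. Then $t'/\alpha=T/T_\lambda$ and $(t')^{1-\alpha}=\alpha T^{1-\alpha}$, so that
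\begin{equation}
[g_{t'}(\bx)]^\alpha=(2\pi T)^{n(1-\alpha)/2}\,g_{T/T_\lambda}(\bx).
\end{equation}
Using $p_{t'}\ge g_{t'}$, the identity $1/(1-\alpha)=1+\lambda$, and then part 1, we get
\begin{align}
\frac n2\log(2\pi T)+(1+\lambda)\log\Pc(\Lambda,T/T_\lambda)
&\le H_\alpha(\tau(\alpha)T)\nonumber\\
&\le H_1(T/e)\le H_\infty(T).
\label{chain}
\end{align}
Letting $\lambda\to0$ gives (\ref{sandwich}). Comparing the two ends of (\ref{chain}), with $T=T_\lambda t$, and using (\ref{minentropy}) gives (\ref{thetabound}). This completes the proof of Theorem \ref{thm:entropy}.

\subsection{Proof of Theorem \ref{thm:capacity}}

After a rotation, we may assume that $\Sigma$ is diagonal.

We begin with the upper bound in part 1. Consider any lattice code, and put $\tilde\Lambda=\Sigma^{-1/2}\Lambda$ and $\tilde{\bu}=\Sigma^{-1/2}\bu$. Fix $s,T>0$, and let $s_j=\max\{s/\sigma_j^2,T\}$. By Jensen's inequality and the energy constraint,
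\begin{equation}
\label{jensen}
Me^{-\calE/(2s)}\le\sum_{\bx\in\calC}e^{-\|\bx\|^2/(2s)}\le\sum_{\bw\in\tilde\Lambda+\tilde{\bu}}\exp\Big\{-\sum_{j=1}^n\frac{w_j^2}{2s_j}\Big\}.
\end{equation}
The Gaussian density with variances $s_1,\ldots,s_n$ is the convolution of $g_T$ with a probability measure. Its sum over $\tilde\Lambda+\tilde{\bu}$ is thus an average of values of the function $p_T$ of $\tilde\Lambda$, and so it is at most $(2\pi T)^{-n/2}\Theta_{\tilde\Lambda}(T)$. Hence, the right-hand side of (\ref{jensen}) is at most $\Theta_{\tilde\Lambda}(T)\prod_j\sqrt{s_j/T}$, that is,
\begin{equation}
\label{counting}
\log M\le\frac{\calE}{2s}+\frac12\sum_{j=1}^n\log^+\frac{s}{T\sigma_j^2}+\log\Theta_{\tilde\Lambda}(T).
\end{equation}
We now take $T=T_\lambda$, apply (\ref{thetabound}) with $t=1$, replace $s$ by $sT_\lambda/e$, and minimize over $s$. The result is
\begin{equation}
\label{oneshot}
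\log M\le L(e\calE/T_\lambda)+(1+\lambda)\log\frac{1}{\Pc}\qquad\mbox{for every }\lambda>0.
\end{equation}
It is clear from (\ref{Ldef}) that $L(c\calE)\le cL(\calE)$ for $c\ge1$. Moreover, the inequality $\log(1+a)\ge2a/(2+a)$, for $a\ge0$, gives
\begin{equation}
\frac{e}{T_\lambda}\le\exp\left\{\frac{1}{2\lambda+1}\right\}\le1+\frac{1}{2\lambda}.
\end{equation}
So if $\Pe\le\epsilon$, then $\log M\le L+L/(2\lambda)+(1+\lambda)\delta$. The choice $\lambda=\sqrt{L/(2\delta)}$ yields the upper bound in (\ref{mainbounds}).

For the lower bound, we first choose the subspace. Let $s_*$ attain the minimum in (\ref{Ldef}), and let $k_-$ and $k_+$ be the numbers of indices $j$ with $e\sigma_j^2<s_*$ and with $e\sigma_j^2\le s_*$, respectively. The signs of the one-sided derivatives at $s_*$ show that $k_-\le\calE/s_*\le k_+$. Put $k=\lfloor\calE/s_*\rfloor$. Then $k_-\le k\le k_+$, and
\begin{equation}
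L=\frac{\calE}{2s_*}+\frac12\sum_{j\le k}\log\frac{s_*}{e\sigma_j^2},
\end{equation}
where all terms are non-negative. It follows that
\begin{equation}
\label{subspace}
k\le2L\qquad\mbox{and}\qquad\frac12\sum_{j\le k}\log\frac{\calE}{k\sigma_j^2}\ge L-\frac12 .
\end{equation}
If $k=0$, then $L<\frac12$ and the lower bound is negative. It then holds trivially, by using the single codeword $\boldsymbol 0$ and a coarse lattice. For $k\ge1$, we use the classical random lattice bound \cite{Poltyrev94,Loeliger97}, whose proof is recalled in Appendix B.

\begin{lemma}
\label{lem:random}
Let $1\le k\le n$, $r>0$ and $0<\eta<1$, and let $\bG$ have dimension $k$. There exists a lattice code with
\begin{equation}
M\ge\prod_{j\le k}\frac{\sqrt{\calE}}{r\sigma_j}\qquad\mbox{and}\qquad
\Pc\ge(1-\eta)\Big(1-\bE\big\{\min\{1,(\|\bG\|/r)^k\}\big\}\Big).
\end{equation}
If $k=n$, then one may take $\eta=0$.
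\end{lemma}

Let $b=k+2\sqrt{k/\epsilon}$ and $r^k=(3/\epsilon)b^{k/2}$. By Chebyshev's inequality, $\Pr\{\|\bG\|^2>b\}\le\epsilon/2$. The expectation in Lemma \ref{lem:random} is therefore at most $\epsilon/2+\epsilon/3$, and $\Pe\le\epsilon$ for small enough $\eta$. By (\ref{subspace}),
\begin{equation}
\log M\ge L-\frac12-\frac k2\log\frac bk-\log\frac3\epsilon\ge L-\sqrt{2L/\epsilon}-\log\frac5\epsilon ,
\end{equation}
where we have used $\frac k2\log\frac bk\le\sqrt{k/\epsilon}$ and $3\sqrt e<5$. This proves part 1.

We turn to part 2. Let $\calE(\Lambda)\le\calE$, fix $s>0$, and let $A$ be the diagonal matrix with entries $a_j=\max\{s,e\sigma_j^2\}$. The set $A^{-1/2}\calV(\Lambda)$ is a fundamental domain of $\Lambda'=A^{-1/2}\Lambda$, and the mean squared norm on it is at most $\calE/s$. The Voronoi cell contains a shortest point of each coset, and so $\calE(\Lambda')\le\calE/s$. By Jensen's inequality and the left half of (\ref{sandwich}),
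\begin{equation}
\log\det\Lambda'-\frac{\calE}{2s}\le\log\int_{\calV(\Lambda')}e^{-\|\bx\|^2/2}\,\mathrm{d}\bx\le h\big(\bG/\sqrt e\bmod\Lambda'\big).
\end{equation}
Applying $A^{1/2}$ adds $\frac12\log\det A$ to both ends. Since $A/e\succeq\Sigma$, the vector $A^{1/2}\bG/\sqrt e$ is distributed as $\bZ+\bN$, with $\bN$ Gaussian and independent of $\bZ$. Thus,
\begin{align}
I(\Lambda)-\frac{\calE}{2s}
&\le h\big((\bZ+\bN)\bmod\Lambda\big)-h(\bZ\bmod\Lambda)\nonumber\\
&=I\big(\bN;(\bZ+\bN)\bmod\Lambda\big)\nonumber\\
&\le I(\bN;\bZ+\bN)=\frac12\sum_{j=1}^n\log^+\frac{s}{e\sigma_j^2}.
\end{align}
Minimizing over $s$ gives $I^*(\calE)\le L$.

For the lower bound, we use the result of \cite{ZF96} that there exist lattices $\Gamma_k\subset\reals^k$ with
\begin{equation}
\xi_k\dfn\log\frac{2\pi e\,\calE(\Gamma_k)}{k(\det\Gamma_k)^{2/k}}\to0\qquad\mbox{as }k\to\infty.
\end{equation}
Take $k$ as in (\ref{subspace}), which is positive when $L\ge\frac12$. Scale $\Gamma_k$ so that its energy is $\calE'<\calE$, and let $\Lambda=\Gamma_k\times a\mathbb{Z}^{n-k}$, with $a$ so small that $\calE(\Lambda)\le\calE$. The last $n-k$ coordinates contribute a non-negative amount to $I(\Lambda)$. In the first $k$ coordinates, reduction modulo a lattice does not increase the entropy of the noise. Letting $\calE'\uparrow\calE$, we obtain
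\begin{equation}
I^*(\calE)\ge\frac12\sum_{j\le k}\log\frac{\calE}{k\sigma_j^2}-\frac{k\xi_k}{2}\ge L-\frac12-\max_{1\le i\le2L}\frac{i|\xi_i|}{2}=L-o(L).
\end{equation}
This completes the proof of Theorem \ref{thm:capacity}.

\subsection{Proof of Theorem \ref{thm:exponents}}

We normalize $\sigma^2=1$, so that $\calE=nS$, and write $\psi(\mu)=\frac12(\mu-1-\log\mu)$.

In part 1, inequality (\ref{oneshot}) shows that for all $n$ and $\lambda$,
\begin{equation}
\label{correctconverse}
-\frac1n\log\Pc^*(n,R)\ge\frac{R-C(eS/T_\lambda)}{1+\lambda}.
\end{equation}
For the reverse inequality, define
\begin{equation}
\mu=\frac{\lambda}{1+\lambda},\qquad\beta=\min\left\{1,\frac{S}{T_\lambda}\right\},\qquad R_\lambda=\frac\beta2\log\frac{S}{\beta\mu}.
\end{equation}
Since $\lambda\log\mu=-\log T_\lambda$, we have
\begin{equation}
\label{tangent}
R_\lambda-(1+\lambda)\beta\psi(\mu)=\frac\beta2\log\frac{eS}{\beta T_\lambda}=C(eS/T_\lambda).
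\end{equation}
The rate $R_\lambda$ is continuous in $\lambda$. It tends to $\infty$ as $\lambda\to0$, and to $C(S)$ as $\lambda\to\infty$. We may therefore fix $\lambda$ with $R_\lambda=R$. Apply Lemma \ref{lem:random} with $k=\lceil\beta n\rceil$, $\eta=\frac12$ and $r^2=nSe^{-2nR/k}$. Then $M\ge e^{nR}$ and $r^2/k\to\mu<1$, and by Cram\'er's theorem,
\begin{equation}
\Pc\ge\frac14\Pr\{\|\bG\|^2\le4^{-1/k}r^2\}\exe e^{-n\beta\psi(\mu)}.
\end{equation}
By (\ref{tangent}), this exponent equals the right-hand side of (\ref{correctconverse}) for the chosen $\lambda$. This proves (\ref{correctexp}).

In part 2, we have $1<\mu\le2$. Apply Lemma \ref{lem:random} with $k=n$ and $r^2=n\mu$, which gives $M\ge e^{nR}$. Let $\rho=\mu-1\in(0,1]$. Using $\min\{1,a\}\le a^\rho$ and $a\le e^{a-1}$, we get
\begin{equation}
\Pe\le\bE\left\{\exp\left[\frac{n\rho}{2}\left(\frac{\|\bG\|^2}{n\mu}-1\right)\right]\right\}=e^{-n\rho/2}\left(1-\frac\rho\mu\right)^{-n/2}=e^{-n\psi(\mu)}.
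\end{equation}
Conversely, suppose that along a subsequence there are codes with $M\ge e^{nR}$ and $\Pe\le e^{-nE_0}$, where $E_0>\psi(\mu)$. Choose $\mu'>\mu$ and $E_1$ such that $\psi(\mu')<E_1<E_0$, and use the same codes with noise of variance $\mu'$. Under that noise, $\frac1n\log(g_{\mu'}/g_1)$ tends to $\psi(\mu')$ in probability. The new error probability is thus at most $e^{nE_1}\Pe+o(1)$, which tends to zero. Theorem \ref{thm:capacity} then gives $R\le C(S/\mu')<C(S/\mu)$. But $S/\mu=e^{2R}\ge e$, so $C(S/\mu)=R$, which is a contradiction.

In part 3, let $n$ be large, and define $b_\pm$ by $\Pr\{\|\bG\|^2>b_\pm\}=\epsilon\pm n^{-1/2}$, where $\bG$ has dimension $n$. By the Berry--Esseen theorem,
\begin{equation}
\label{quantile}
b_\pm=n+\sqrt{2n}\,Q^{-1}(\epsilon)+O(1).
\end{equation}
Lemma \ref{lem:random}, with $k=n$ and $r^n=\sqrt n\,b_-^{n/2}$, gives a code with $\Pe\le\epsilon$ and
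\begin{equation}
\label{seconddirect}
\log M\ge\frac n2\log\frac{nS}{b_-}-\frac12\log n\ge\frac n2\log S-\frac{b_--n}{2}-\frac12\log n .
\end{equation}
For the converse, since $S>e$, there is an $\alpha\in(0,1)$ with $\tau(\alpha)=1/S$. Using (\ref{counting}) with $s=T=S$, then (\ref{minentropy}), and then part 1 of Theorem \ref{thm:entropy}, we have
\begin{equation}
\log M\le\frac n2\log(2\pi eS)-H_\infty(S)\le\frac n2\log(2\pi eS)-H_\alpha(1).
\end{equation}
If $\Pe\le\epsilon$, then the set $\calV\cap\{\bz:\|\bz\|^2>b_+\}$ has probability at least $n^{-1/2}$ under $g_1$. On this set, $g_1^{\alpha-1}\ge[(2\pi)^{n/2}e^{b_+/2}]^{1-\alpha}$. Therefore,
\begin{equation}
H_\alpha(1)\ge\frac{1}{1-\alpha}\log\int_{\calV}g_1^\alpha\ge\frac n2\log(2\pi)+\frac{b_+}{2}-\frac{\log n}{2(1-\alpha)},
\end{equation}
and so $\log M\le\frac n2\log S-\frac12(b_+-n)+O(\log n)$. Together with (\ref{quantile}) and (\ref{seconddirect}), this completes the proof of Theorem \ref{thm:exponents}.

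\section{Conclusions}

When the decoder searches a full lattice, the loss of the ML metric is not caused by random coding. On every Gaussian channel, the best lattice with the best shaping has the same rate as a random lattice in a suitable subspace. Compensation by the decoding metric, as in \cite{EZ04} and \cite{MB22}, is therefore necessary for reaching capacity.

The following problems remain open:
\begin{enumerate}
\item We have not determined the reliability function outside the range of Theorem \ref{thm:exponents}, nor the dispersion for $S\le e$.
\item If the channel output is scaled by a coefficient other than one or the MMSE coefficient, then the effective noise depends on the codeword. What is the capacity in that case, when the lattice is optimized?
\item For a general discrete memoryless channel, which additive metrics achieve the mutual information on some sequence of linear extension codes, not necessarily random ones?
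\end{enumerate}

\section*{Appendix A}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

Here we prove Lemma \ref{lem:corr}. Define
\begin{equation}
a(\by)=\bE\{\phi(\bX)|\bY=\by\},\qquad b(\bx)=\bE\{a(\sqrt\gamma\,\bx+\bG)\}.
\end{equation}
Both functions are bounded, and $a(\bY)$ and $b(\bX)$ have zero mean. The function $b$ is smooth, with
\begin{equation}
\nabla b(\bx)=\sqrt\gamma\,\bE\{\bG\,a(\sqrt\gamma\,\bx+\bG)\}.
\end{equation}
The constant $1$ and the components of $\bG$ are orthonormal, so Bessel's inequality gives
\begin{equation}
\|\nabla b(\bx)\|^2\le\gamma\left[\bE\{a^2(\bY)|\bX=\bx\}-b^2(\bx)\right].
\end{equation}
Since $\nabla^2W\succeq\alpha I$, the Brascamp--Lieb inequality \cite{BL76} states that $\mathrm{Var}\{b(\bX)\}\le\alpha^{-1}\bE\{\|\nabla b(\bX)\|^2\}$. Combining the two inequalities and rearranging, we obtain
\begin{equation}
\bE\{b^2(\bX)\}\le\frac{\gamma}{\alpha+\gamma}\,\bE\{a^2(\bY)\}.
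\end{equation}
Finally, $\bE\{a^2(\bY)\}=\bE\{\phi(\bX)a(\bY)\}=\bE\{\phi(\bX)b(\bX)\}$. By the Cauchy--Schwarz inequality,
\begin{equation}
\big(\bE\{a^2(\bY)\}\big)^2\le\bE\{\phi^2(\bX)\}\cdot\frac{\gamma}{\alpha+\gamma}\,\bE\{a^2(\bY)\},
\end{equation}
which proves the lemma.

\section*{Appendix B}
\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}

Here we prove Lemma \ref{lem:random}. We work in the whitened coordinates $\bw=\Sigma^{-1/2}\bx$, with $\Sigma$ diagonal. Let $\Omega$ be the volume of a ball of radius $r$ in $\reals^k$.

For $k\ge2$, Siegel's mean value theorem \cite{Siegel45} provides a random lattice of determinant $\Omega$ such that the expected number of its non-zero points in any Borel set is the volume of that set divided by $\Omega$. A noise vector $\bz$ can cause an error only if the closed ball of radius $\|\bz\|$ around $\bz$ contains a non-zero lattice point. For fixed $\bz$, this has probability at most $\min\{1,(\|\bz\|/r)^k\}$. Hence, there is a lattice $\Lambda_0\subset\reals^k$ of determinant $\Omega$ with
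\begin{equation}
1-\Pc(\Lambda_0,1)\le\bE\big\{\min\{1,(\|\bG\|/r)^k\}\big\}.
\end{equation}
For $k=1$, the lattice $\Lambda_0=2r\mathbb{Z}$ has the same properties.

The ellipsoid $\{\bw:\sum_{j\le k}\sigma_j^2w_j^2\le\calE\}$ has volume $\Omega\prod_{j\le k}\sqrt{\calE}/(r\sigma_j)$. By averaging over all shifts, some translate of $\Lambda_0$ has at least $\prod_{j\le k}\sqrt{\calE}/(r\sigma_j)$ points in it. These points, padded with $n-k$ zeros, are the codewords. They lie in a translate of $\Lambda_0\times a\mathbb{Z}^{n-k}$, and
\begin{equation}
\Pc(\Lambda_0\times a\mathbb{Z}^{n-k},1)=\Pc(\Lambda_0,1)\,[1-2Q(a/2)]^{n-k}.
\end{equation}
The last factor equals one if $k=n$, and it exceeds $1-\eta$ for large $a$ otherwise. This proves the lemma.

\end{document}
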